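\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks

\begin{document}

\title[Vortex approximation for measure initial vorticity]{Optimal vortex approximation of the 2D Navier--Stokes equation with a finite measure as initial vorticity}
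\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantitative propagation of chaos for the viscous point vortex model in the plane when the initial vorticity is an arbitrary finite signed measure. The Biot--Savart kernel is not truncated, the viscosity is any positive number, and no regularity, moment or smallness condition is imposed. The $N$-particle relative entropy is bounded independently of $N$, so the empirical vorticity converges at the optimal rate $N^{-1/2}$. For equal circulations the bound depends only on the Reynolds number: it is uniform in time and holds for every initial configuration. The proof extends the disintegration over intensities used by Shao and Zhao to a disintegration over starting points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}
This paper concerns the particle approximation of the vorticity equation
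\begin{equation}\label{eq:ns}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad (t,x)\in(0,\infty)\times\R^2,
\end{equation}
where $\nu>0$ and the initial datum $\omega_0$ is a finite signed measure. This class is invariant under the scaling of the equation, and it contains vortex patches, vortex sheets and point vortices. Global solutions were constructed in \cite{GMO88}. Gallagher and Gallay \cite{GG05}, building on \cite{GW05}, proved that they are unique for every $\omega_0$.

The particle system is the one underlying Chorin's random vortex method \cite{Cho73}:
\begin{equation}\label{eq:vortex}
\mathrm{d}X_i=\frac1N\sum_{j\ne i}\xi_jK(X_i-X_j)\dd t+\sqrt{2\nu}\dd B_i,\qquad X_i(0)=Y_i,\qquad i=1,\dots,N,
\end{equation}
with independent planar Brownian motions $B_i$. We call $(\xi_i,Y_i)$ the \emph{mark} of the $i$-th vortex. The question we settle is whether \eqref{eq:vortex} approximates \eqref{eq:ns} at the Monte Carlo rate in the whole well-posedness class of \cite{GG05}.

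Propagation of chaos for \eqref{eq:vortex} was first proved by Osada \cite{Osa86}, for bounded data and large viscosity. Fournier, Hauray and Mischler \cite{FHM14} treated every $\nu>0$ and data with finite entropy and a finite moment. Their compactness argument gives no rate. M\'el\'eard \cite{Mel01} considered measure data for a system with a cut-off kernel.

Rates for the exact kernel begin with the relative entropy method of Jabin and Wang \cite{JW18}, which applies on the torus to regular positive densities. Guillin, Le Bris and Monmarch\'e \cite{GLM} made the estimate uniform in time. S.~Wang \cite{Wan24} obtained the sharp rate for marginals at large viscosity. Shao and Zhao \cite{SZ24} added random intensities and environmental noise by comparing conditional laws.

In the plane, the closest results are those of Feng and Wang \cite{FW23,FW24}. They allow general bounded circulations and bound the $N$-particle entropy by $C(1+t)^C$, provided that the initial density satisfies
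\begin{equation}\label{eq:FW}
g_0\le Ce^{-|x|^2/C},\qquad |\nabla\log g_0|\le C(1+|x|),\qquad |\nabla^2\log g_0|\le C(1+|x|^2).
\end{equation}
Long-time estimates on the whole space, again for regular data, appear in \cite{MRW24,RS24}. The recent quantitative results \cite{dS26} and \cite{NS26} concern, respectively, moderate interactions and noiseless systems with a regular limit. To our knowledge, the rate $N^{-1/2}$ for \eqref{eq:vortex} was not known even for a vortex patch.

To state our results, let the marks be independent, with laws $\pi_1,\dots,\pi_N$ on $[-A,A]\times\R^2$. The laws may differ, and they may be Dirac masses. Put
\begin{equation}\label{eq:data}
\pi=\frac1N\sum_{i=1}^N\pi_i,\qquad \omega_0(\mathrm{d}y)=\int_{[-A,A]}\xi\,\pi(\mathrm{d}\xi,\mathrm{d}y).
\end{equation}
Let $(\omega,u)$ solve \eqref{eq:ns} with datum $\omega_0$. Let $p^y_t$ be the solution of $\partial_tp+u\cdot\nabla p=\nu\Delta p$ issued from $\delta_y$ (see Proposition \ref{prop:known}). We compare
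\begin{equation}\label{eq:laws}
F^N_t=\mathcal L\big((\xi_i,Y_i,X_i(t))_{i\le N}\big)\quad\text{with}\quad \bar F^N_t=\bigotimes_{i=1}^NP_{i,t},\qquad P_{i,t}=\pi_i(\mathrm{d}\xi,\mathrm{d}y)\,p_t^y(x)\dd x .
\end{equation}
Several vortices may start at the same point; the system is still well posed in law (Proposition \ref{prop:vortex}). Throughout, the relative entropy $H$ is \emph{not} divided by $N$.

\begin{theorem}\label{thm:main}
There are constants $\eta_0>0$ and $C<\infty$, depending only on $A/\nu$, with the following property. If $\ell\in(0,\infty]$ satisfies
\begin{equation}\label{eq:ell}
(\pi\otimes\pi)\big\{\xi\ne\xi',\ |y-y'|<\ell\big\}\le\eta_0,
\end{equation}
then for all $t>0$,
\begin{equation}\label{eq:main}
H(F_t^N|\bar F_t^N)\le C\Big(1+\frac{\nu t}{\ell^2}\Big)^{C}.
\end{equation}
\end{theorem}

By monotone convergence, \eqref{eq:ell} holds for some $\ell>0$ whenever $(\pi\otimes\pi)\{\xi\ne\xi',\,y=y'\}=0$. This is the case if the law of $y$ has no atoms. For i.i.d.\ data the global entropy bound of \cite{FW24} therefore holds without any of the conditions \eqref{eq:FW}. It is also the case if $\xi$ is a function of $y$, and this covers every finite measure. Write $\omega^N_t=\frac1N\sum_i\xi_i\delta_{X_i(t)}$.

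\begin{corollary}\label{cor:measure}
Let $\omega_0\neq0$ be any finite signed measure on $\R^2$, and let $A=|\omega_0|(\R^2)$. Let the $Y_i$ be i.i.d.\ with law $|\omega_0|/A$, and set $\xi_i=A\frac{\mathrm{d}\omega_0}{\mathrm{d}|\omega_0|}(Y_i)$. There are $\ell=\ell(\omega_0,\nu)>0$ and $C=C(A/\nu)$ such that, with $D_t=C(1+\nu t/\ell^2)^C$, the following bounds hold for all $N\ge2$ and $t>0$:
\begin{align*}
\E|\langle\varphi,\omega_t^N-\omega_t\rangle|^2&\le A^2\|\varphi\|_\infty^2\,\frac{D_t}N&&\text{for bounded Borel }\varphi,\\
\E\|\omega_t^N-\omega_t\|_{H^{-s}}^2&\le C_sA^2\,\frac{D_t}N&&\text{for }s>1,\\
\|F_t^{N,k}-P_{1,t}^{\otimes k}\|_{TV}^2&\le k\,\frac{D_t}N&&\text{for }k\le N.
\end{align*}
Here $F_t^{N,k}$ is the $k$-particle marginal. If $\omega_0$ has one sign, then one can take $\ell=\infty$.
\end{corollary}

For equal circulations, the initial positions need not be random.

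\begin{corollary}\label{cor:det}
Let $\xi_i=A$ for all $i$, and let $Y_i=y_i$ be arbitrary points of $\R^2$. Let $\omega$ solve \eqref{eq:ns} with datum $\frac AN\sum_i\delta_{y_i}$. Then, with $C=C(A/\nu)$,
\[
\sup_{t>0}H\Big(\mathcal L(X(t))\,\Big|\,\bigotimes_{i=1}^Np_t^{y_i}\Big)\le C,\qquad \sup_{t>0}\E|\langle\varphi,\omega^N_t-\omega_t\rangle|^2\le\frac{CA^2\|\varphi\|_\infty^2}{N}.
\]
\end{corollary}

The rate for $\omega^N_t$ cannot be improved (Remark \ref{rem:sharp}). We make no such claim for the marginals, or for the growth in time when circulations differ. The constants are not explicit, because one lemma is proved by compactness.

\subsection{Methodology and difficulties}
Shao and Zhao \cite{SZ24} freeze the intensities, evolve the relative entropy of the conditional laws, and integrate the intensities back in before applying a large deviation estimate. We follow this scheme, but we also freeze the starting points. The reference density of one vortex is then the fundamental solution $p_t^y$. However rough $\omega_0$ is, $p_t^y$ has two-sided Gaussian bounds at scale $\sqrt{\nu t}$, and its logarithmic derivatives can be estimated by Hamilton's method \cite{Ham93}, as in \cite{FW23}.

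The main difficulty is that the problem is critical. The argument of \cite{JW18} then gives at best $tH'\le C(H+1)$, which yields nothing when started at $t=0$. We replace it by
\begin{equation}\label{eq:scheme}
tH'\le\big(-c+C\1_{\mathcal B}(t)\big)H+C,
\end{equation}
where the set $\mathcal B$ has bounded $\mathrm{d}t/t$-measure in $(0,\ell^2/\nu)$. This rests on three facts.

First, $p_t^y$ satisfies a logarithmic Sobolev inequality with constant $C\nu t$. The viscous dissipation thus acts at the critical rate $1/t$. The unconditioned law has no such inequality in general. The use of a logarithmic Sobolev inequality to absorb the error terms comes from \cite{GLM}.

Second, interactions at distances much smaller than $\sqrt{\nu t}$ cost only a small multiple of $H/t$. This follows from a Gaussian upper bound for the $N$-particle density whose constant grows only exponentially in $N$.

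Third, at most scales a typical pair of starting points is either very far apart or very close. Distant pairs interact weakly. A tight cluster is close to an Oseen vortex by \cite{GW05}, and equal vortices in an Oseen profile produce no relative entropy (compare the self-similar analysis in \cite{FJ13,RS24}). The remaining scales form $\mathcal B$. We count them by a pigeonhole argument of the kind used in quantitative stratification \cite{CN13}.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:pre} fixes the setting and proves two exponential estimates. Section \ref{sec:cond} states the properties of $p_t^y$ that we need. Section \ref{sec:quant} proves the main results. The lemmas of Section \ref{sec:cond} are proved in Section \ref{sec:fund}, and the particle system is constructed in Appendix \ref{app}.

\medskip
\noindent\textbf{Notations.}
\begin{enumerate}
\item Points of $E=[-A,A]\times\R^2\times\R^2$ are written $z=(\xi,y,x)$. The vector of all marks is $m=(\xi_i,y_i)_{i\le N}$.
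\item $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$ is the planar heat kernel.
\item $P(g)$ and $\E_Pg$ both denote $\int g\dd P$.
\item For matrices, $|V|$ is the Frobenius norm, $V:R=\sum_{a,b}V_{ab}R_{ab}$ and $(\Div V)_a=\sum_b\partial_bV_{ab}$.
\item Constants $c,C$ depend only on $A/\nu$ unless stated otherwise.
\end{enumerate}

\section{Preliminary}\label{sec:pre}

\subsection{Assumptions}
\begin{assumption}
We have $N\geq 2$. The marks are independent of each other and of the Brownian motions, and $|\xi_i|\le A$.
\end{assumption}
Replacing $(t,\xi_i)$ by $(\nu t,\xi_i/\nu)$ and enlarging $A$, we assume from now on that
\[
\nu=1,\qquad A\ge1 .
\]
If all starting points are divided by $\sqrt\tau$, then $A$ is unchanged, while $\omega_t(x)$ and $p^y_t(x)$ become $\tau\omega_{\tau t}(\sqrt\tau x)$ and $\tau p_{\tau t}^{\sqrt\tau y}(\sqrt\tau x)$. A scale-invariant estimate whose constant depends only on $A$ may therefore be proved at $t=1$.

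\subsection{The regularized kernel}
Osada's representation of $K$ as the divergence of a bounded matrix is central in \cite{JW18,SZ24}. We use the version $K=\Div(K\otimes x)$, which follows from homogeneity. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. For $r>0$ define
\[
V_r(x)=\chi(|x|/r)\,K(x)\otimes x,\qquad K_r=\Div V_r=\Big(\chi(|x|/r)+\tfrac{|x|}r\chi'(|x|/r)\Big)K .
\]
The field $K_r$ is smooth, odd and divergence free. Moreover,
\begin{equation}\label{eq:kernel}
K_r(x)\cdot x=0,\qquad |K_r(x)|\le\frac C{r+|x|},\qquad K_r=K\text{ on }\{|x|\ge r\},\qquad |V_r|\le\frac1{2\pi}.
\end{equation}

\subsection{Relative entropy and exponential estimates}
For probability measures $F\ll\bar F$, set
\[
H(F|\bar F)=\E_F\log\frac{\mathrm{d}F}{\mathrm{d}\bar F},\qquad I(F|\bar F)=\E_F\Big|\nabla\log\frac{\mathrm{d}F}{\mathrm{d}\bar F}\Big|^2 .
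\]
On $E^N$ the gradient acts only on $x_1,\dots,x_N$. We use repeatedly the variational inequality
\begin{equation}\label{eq:DV}
\E_F\Psi\le H(F|\bar F)+\log\E_{\bar F}e^{\Psi}.
\end{equation}

The next two lemmas take the place of the large deviation estimates of \cite{JW18}. They require smallness only in $L^2$. The first uses an argument of Pinelis \cite{Pin94}.

\begin{lemma}\label{lem:hilbert}
Let $(Z_j)$ be at most $N$ independent centered random elements of a separable Hilbert space. Suppose that $\|Z_j\|\le b$ and $\frac1N\sum_j\E\|Z_j\|^2\le\frac14e^{-4b^2}$. Then
\[
\E\exp\Big(\frac1N\Big\|\sum_jZ_j\Big\|^2\Big)\le3 .
\]
The second hypothesis is automatic if $b\le\frac14$.
\end{lemma}

\begin{proof}
The second derivative of $x\mapsto\cosh\|x\|$ in a direction $v$ is at most $\|v\|^2\cosh\|x\|$. For fixed $x$ and $\lambda>0$, Taylor's formula gives
\[
\E\cosh\|x+\lambda Z_j\|\le\cosh\|x\|\,\big(1+\tfrac12\lambda^2e^{\lambda b}\E\|Z_j\|^2\big).
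\]
Let $Z=\sum_jZ_j$. By iteration, $\E\cosh(\lambda\|Z\|)\le e^{N\lambda^2/8}$ for $\lambda\le4b$. For $\rho\le Nb$, take $\lambda=4\rho/N$ to get $\mathbb P(\|Z\|\ge\rho)\le2e^{-2\rho^2/N}$. For $\rho>Nb$ the probability vanishes. Hence $\E e^{\|Z\|^2/N}\le1+\int_0^\infty 2e^{-v}\dd v=3$.
\end{proof}

Let $P_1,\dots,P_N$ be probability measures on $E$, and put $P=\frac1N\sum_iP_i$ and $\bar F=\bigotimes_iP_i$. For a kernel $\phi$ on $E^2$ and $S\subset\{1,\dots,N\}$, define
\[
\phi_{ij}=\iint\phi\dd(\delta_{z_i}-P_i)\otimes(\delta_{z_j}-P_j),\qquad U(\phi)=\frac1N\sum_{i\ne j}\phi_{ij},\qquad U_S(\phi)=\frac1N\sum_{i\in S,\,j\notin S}\phi_{ij}.
\]
We have the standard decoupling identity (see \cite{dlPG99})
\begin{equation}\label{eq:decouple}
U(\phi)=2^{-N}\sum_S4U_S(\phi).
\end{equation}

\begin{lemma}\label{lem:quad}
For every $B\ge1$ there is $\sigma(B)>0$ such that the following holds. If
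\[
|\phi(z,z')|\le\Phi(z),\qquad P(e^{18\Phi})\le B,\qquad \|\phi\|_{L^2(P\otimes P)}\le\sigma(B),
\]
then $\E_FU(\phi)\le H(F|\bar F)+2$ for every probability measure $F$ on $E^N$ with $H(F|\bar F)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:DV} and \eqref{eq:decouple}, it suffices to show that $\E_{\bar F}e^{4U_S(\phi)}\le3$ for each $S$. For $j\notin S$ put
\[
Z_j=4\int\phi(\cdot,z')\,(\delta_{z_j}-P_j)(\mathrm{d}z'),\qquad g=\frac1N\sum_{j\notin S}Z_j .
\]
Then $|g|\le8\Phi$ and $4U_S(\phi)=\sum_{i\in S}(g(z_i)-P_i(g))$. Also,
\[
\log P_i(e^g)-P_i(g)\le P_i(e^g-1-g)\le\tfrac12P_i(g^2e^{8\Phi}).
\]
Let $\|\cdot\|$ be the norm of $L^2(e^{8\Phi}P)$. Integrating first in $(z_i)_{i\in S}$, we obtain
\[
\E_{\bar F}e^{4U_S(\phi)}\le\E_{\bar F}\exp\Big(\frac1N\Big\|\sum_{j\notin S}Z_j\Big\|^2\Big).
\]
Since $\Phi^2\le e^{2\Phi}$, we have $\|Z_j\|^2\le64B$. The Cauchy--Schwarz inequality gives
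\[
\frac1N\sum_{j\notin S}\E\|Z_j\|^2\le16\iint|\phi|\,\Phi e^{8\Phi}\dd P\otimes P\le16\sqrt B\,\sigma(B).
\]
For $\sigma(B)$ small enough, Lemma \ref{lem:hilbert} applies.
\end{proof}

\subsection{Definitions of solutions}
\begin{definition}\label{def:ns}
A solution of \eqref{eq:ns} with datum $\omega_0$ is a mild solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ such that $\sup_t\|\omega_t\|_{L^1}<\infty$ and $\langle\varphi,\omega_t\rangle\to\langle\varphi,\omega_0\rangle$ as $t\to0$ for all $\varphi\in C_0(\R^2)$.
\end{definition}

\begin{definition}\label{def:vortex}
Consider a filtered probability space carrying $(\mathcal F_t)$-Brownian motions and $\mathcal F_0$-measurable marks. A solution of \eqref{eq:vortex} is a continuous adapted process $X$ with $X_i(0)=Y_i$ such that, almost surely, the points $X_i(t)$ are distinct for all $t>0$ and the equation holds on every interval $[s,t]\subset(0,\infty)$.
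\end{definition}

When the $Y_i$ are distinct, this is the usual notion of solution.

\section{The McKean--Vlasov equation conditioned on its starting point}\label{sec:cond}

In this section $\omega_0$ is any signed measure with $|\omega_0|(\R^2)\le A$.

\subsection{Well-posedness}
We recall the following known facts. Part (i) is \cite[Theorems 1.1 and 1.2]{GG05}. For part (ii), see \cite{GMO88} and \cite[Chapter 2]{GGS10}. Part (iii) is due to \cite{Osa87,GMO88}; see also \cite[Sections 2.1 and 3]{GG05}.

\begin{proposition}\label{prop:known}
(i) Equation \eqref{eq:ns} has exactly one solution with datum $\omega_0$. If $\omega_0=\alpha\delta_0$, it is the Oseen vortex $\alpha G_t$.

(ii) The solution is smooth for $t>0$, and for all $k\ge0$,
\begin{equation}\label{eq:ubound}
\|\nabla^k\omega_t\|_\infty\le C_kt^{-1-k/2},\qquad \|\nabla^ku_t\|_\infty\le C_kt^{-(k+1)/2}.
\end{equation}

(iii) The fundamental solution $\Gamma(t,x;s,y)$ of $\partial_t+u\cdot\nabla-\Delta$ extends continuously to $s=0$, and the Chapman--Kolmogorov identity remains valid there. The function $p_t^y(x)=\Gamma(t,x;0,y)$ is a probability density in $x$, and
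\begin{equation}\label{eq:gauss}
\frac1{Ct}e^{-C|x-y|^2/t}\le p^y_t(x)\le\frac Cte^{-|x-y|^2/Ct},\qquad \omega_t=\int p^y_t\,\omega_0(\mathrm{d}y).
\end{equation}
\end{proposition}

Interior parabolic regularity then gives $\|\nabla^kp_t^y\|_\infty\le C_kt^{-1-k/2}$. The density $p_t^y$ is the law at time $t$ of the McKean--Vlasov diffusion $\mathrm{d}\bar X=u_t(\bar X)\dd t+\sqrt2\dd B$, given $\bar X(0)=y$.

\subsection{Estimates for the conditional laws}
The following three lemmas are proved in Section \ref{sec:fund}.

\begin{lemma}\label{lem:log}
For all $t>0$ and $x,y\in\R^2$,
\[
|\nabla\log p_t^y(x)|^2+\frac{|\nabla^2p_t^y(x)|}{p_t^y(x)}\le\frac{C_0}t\Big(1+\frac{|x-y|^2}t\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:lsi}
There is $C_*\ge1$, depending only on $A$, such that $H(q|p_t^y)\le C_*t\,I(q|p_t^y)$ for all $t>0$, $y\in\R^2$ and all probability densities $q$.
\end{lemma}

The last lemma says that $p_1^y$ is nearly Gaussian when $\omega_0$ has little mass in a wide annulus around $y$.

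\begin{lemma}\label{lem:oseen}
There is a function $\varrho$, depending only on $A$, with $\varrho(\zeta)\to0$ as $\zeta\to0$, such that the following holds. If $\zeta\in(0,1)$ and $|\omega_0|\{y':\zeta<|y'-y|<1/\zeta\}\le\zeta$, then
\[
J(y):=\int\Big|\nabla\log p_1^y(x)+\frac{x-y}2\Big|^2p_1^y(x)\dd x\le\varrho(\zeta).
\]
\end{lemma}

\section{Quantitative convergence}\label{sec:quant}

\subsection{Stochastic point vortex model}
For $\delta>0$, let $b^\delta=(b_i^\delta)_{i\le N}$ with $b_i^\delta=\frac1N\sum_{j\ne i}\xi_jK_\delta(x_i-x_j)$. Given a solution $X$ of \eqref{eq:vortex} and $t_0>0$, define $X^\delta$ on $[t_0,\infty)$ by
\begin{equation}\label{eq:reg}
\mathrm{d}X^\delta=b^\delta(X^\delta)\dd t+\sqrt2\dd B,\qquad X^\delta(t_0)=X(t_0).
\end{equation}

\begin{proposition}\label{prop:vortex}
System \eqref{eq:vortex} has a solution, which is unique in law. For $t>t_0$, we have $X^\delta(t)\to X(t)$ almost surely as $\delta\to0$. Given the marks $m$, the vector $X^\delta(t)$ has a smooth positive density $f^m$ that satisfies
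\begin{equation}\label{eq:apriori}
f^m(x_1,\dots,x_N)\le C_1^N\prod_{i=1}^NG_{\Lambda t}(x_i-y_i).
\end{equation}
The constants $C_1,\Lambda\ge1$ depend only on $A$.
\end{proposition}

The proof is in Appendix \ref{app}. We call a probability measure $F$ on $E^N$ \emph{admissible at time $t$} if its marks have law $\pi^N=\bigotimes_i\pi_i$ and its conditional densities $f^m$ are smooth, positive and satisfy \eqref{eq:apriori}. Write $\bar p^m_t=\bigotimes_ip_t^{y_i}$. Since $F$ and $\bar F^N_t$ give the marks the same law, disintegration yields
\begin{equation}\label{eq:disint}
H(F|\bar F_t^N)=\int H(f^m|\bar p_t^m)\,\pi^N(\mathrm{d}m),\qquad I(F|\bar F_t^N)=\int I(f^m|\bar p_t^m)\,\pi^N(\mathrm{d}m).
\end{equation}
Lemma \ref{lem:lsi} tensorizes for each fixed $m$. Therefore
\begin{equation}\label{eq:lsiN}
H(F|\bar F_t^N)\le C_*t\,I(F|\bar F_t^N).
\end{equation}

Put $w_t(z)=1+|x-y|^2/t$. By \eqref{eq:apriori}, $\E_F\exp(c\sum_iw_t(z_i))\le C^N$. Jensen's inequality gives $\E_F\exp(\frac cN\sum_iw_t(z_i))\le C$. Using also the lower bound in \eqref{eq:gauss}, we obtain the a priori estimates
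\begin{equation}\label{eq:crude}
\E_F\Big(\sum_iw_t(z_i)\Big)^2\le CN^2,\qquad H(F|\bar F_t^N)\le CN .
\end{equation}

\subsection{Evolving the relative entropy}
Set $\beta_t(z)=\nabla\log p_t^y(x)$, and define the entropy production
\[
\cR_t^\delta(F)=-\E_F\sum_{i=1}^N\big(b_i^\delta-u_t(x_i)\big)\cdot\beta_t(z_i).
\]

\begin{lemma}\label{lem:evol}
Let $F^\delta_t$ be the law of $(\xi_i,Y_i,X_i^\delta(t))_{i\le N}$. Then $H(F_t^\delta|\bar F_t^N)$ is locally absolutely continuous on $(t_0,\infty)$, and for almost every $t$,
\[
\frac{\mathrm{d}}{\mathrm{d}t}H(F^\delta_t|\bar F_t^N)=-I(F_t^\delta|\bar F_t^N)+\cR^\delta_t(F^\delta_t).
\]
\end{lemma}

\begin{proof}
Fix $m$ and drop it from the notation. We have $\partial_tf+b^\delta\cdot\nabla f=\Delta f$, where $b^\delta$ is divergence free and bounded together with all its derivatives. Hence $\frac{\mathrm{d}}{\mathrm{d}t}\int f\log f=-\int|\nabla f|^2/f$.

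By Lemma \ref{lem:log} and the equation for $p^y$, the function $\log\bar p$, its time derivative and its first two space derivatives grow at most quadratically. It\^o's formula and an integration by parts give
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int f\log\bar p=\int f|\nabla\log\bar p|^2-2\int\nabla f\cdot\nabla\log\bar p+\sum_i\int f\,(b_i^\delta-u_t(x_i))\cdot\beta_t(z_i).
\]
Subtract the two identities and integrate in time. By \eqref{eq:apriori}, the last term is bounded uniformly in $m$ on compact time intervals. We may thus integrate in $m$ and use \eqref{eq:disint}.
\end{proof}

For $\eta\in(0,1)$, the following quantity detects the exceptional scales:
\begin{equation}\label{eq:Theta}
\Theta_\eta(t)=(\pi\otimes\pi)\big\{\eta\sqrt t<|y-y'|<\sqrt t/\eta\big\}+(\pi\otimes\pi)\big\{\xi\ne\xi',\ |y-y'|\le\eta\sqrt t\big\}.
\end{equation}

\begin{proposition}\label{prop:key}
For every $\eps\in(0,1]$ there are $r,\eta\in(0,1)$ and $C$, depending only on $A$ and $\eps$, such that the following holds. Let $F$ be admissible at time $t$, with $I(F|\bar F^N_t)<\infty$, and let $\delta\le r\sqrt t/N$. Then
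\[
t\,\cR_t^\delta(F)\le\frac t2\,I(F|\bar F_t^N)+\big(\eps+C\1_{\{\Theta_\eta(t)>\eta\}}\big)H(F|\bar F_t^N)+C .
\]
\end{proposition}

\begin{proof}
The statement is scale invariant, so we take $t=1$ and drop the time index. We write $H,I$ for the two functionals, $\bar F=\bar F^N_1$ and $P=\frac1N\sum_iP_i$. We choose $r$ in Step 2 and then $\eta$ in Step 3.

\smallskip
\emph{Step 1: Reduction to centered sums.}
Let $\omega^j=\int\xi p^y\,\pi_j(\mathrm{d}\xi,\mathrm{d}y)$. By \eqref{eq:gauss}, $\omega=\frac1N\sum_j\omega^j$ and $\|\omega^j\|_{L^1}+\|\omega^j\|_\infty\le C$. We have
\[
b_i^\delta-u(x_i)=\frac1N\sum_{j\ne i}\big(\xi_jK_\delta(x_i-x_j)-K_\delta*\omega^j(x_i)\big)+e_i,
\]
where $e_i=(K_\delta-K)*\omega(x_i)-\frac1NK_\delta*\omega^i(x_i)$. By \eqref{eq:kernel}, $|e_i|\le C\delta+C/N\le C/N$. Lemma \ref{lem:log} and \eqref{eq:crude} show that these errors contribute at most $C$ to $\cR^\delta(F)$.

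Put $W=V_\delta-V_r$, so that $K_\delta=\Div W+K_r$. Define
\[
\phi^{\rm n}(z,z')=\xi'\,(\Div W)(x-x')\cdot\beta(z),\qquad \phi^{\rm f}(z,z')=\xi'K_r(x-x')\cdot\beta(z).
\]
The fields $\Div W$ and $K_r$ are divergence free, and $\beta p^y=\nabla p^y$. Both kernels therefore have zero integral in $z$ against each $P_i$. It follows that
\begin{equation}\label{eq:split}
\cR^\delta(F)\le-\E_FU(\phi^{\rm n})-\E_FU(\phi^{\rm f})+C .
\end{equation}

\smallskip
\emph{Step 2: The near field.}
The matrix $W$ is smooth, is supported in $\{|x|\le r\}$, and satisfies $|W|\le1/2\pi$. Fix $S\subset\{1,\dots,N\}$ and set
\[
\cW(x)=\frac1N\sum_{j\notin S}\int\xi'W(x-x')\,(\delta_{z_j}-P_j)(\mathrm{d}z').
\]
This field depends only on $(z_j)_{j\notin S}$, and $U_S(\phi^{\rm n})=\sum_{i\in S}\Div\cW(x_i)\cdot\beta(z_i)$. Let $R(z)=\nabla^2p^y(x)/p^y(x)$. Integration by parts in $x_i$ and Young's inequality give
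\begin{align}
-\E_FU_S(\phi^{\rm n})&=\E_F\sum_{i\in S}\Big(\beta(z_i)\cdot\cW(x_i)\nabla_{x_i}\log\frac{\mathrm{d}F}{\mathrm{d}\bar F}+\cW(x_i):R(z_i)\Big)\nonumber\\
&\le\frac18I+\E_F\sum_{i\in S}g(z_i),\label{eq:ibp}
\end{align}
where $g(z)=2|\cW(x)|^2|\beta(z)|^2+\cW(x):R(z)$.

By \eqref{eq:gauss}, there is $c_0>0$ such that $p^y(x)w(z)^2e^{c_0w(z)}\le C$. Put
\[
\lambda=\frac8\eps,\qquad\kappa=\min\Big\{\frac12,\frac{c_0}{\lambda C_0}\Big\},\qquad \cG=\{\|\cW\|_\infty\le\kappa\}.
\]
The event $\cG$ also depends only on $(z_j)_{j\notin S}$.

On $\cG$, Lemma \ref{lem:log} gives $|g|\le C_0|\cW|w$, and so $\lambda|g|\le c_0w$. Moreover $P_i(\cW:R)=0$, because $\Div\Div\cW=0$. Hence, on $\cG$,
\[
\log P_i(e^{\lambda g})\le\lambda P_i(g)+\frac{\lambda^2}2P_i\big(g^2e^{\lambda|g|}\big)\le C_2\lambda^2\|\cW\|_{L^2(\R^2)}^2,
\]
with $C_2$ depending only on $A$. Integrating first in $(z_i)_{i\in S}$, we get
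\[
\E_{\bar F}\exp\Big(\lambda\1_\cG\sum_{i\in S}g(z_i)\Big)\le\E_{\bar F}\exp\big(C_2\lambda^2N\|\cW\|_{L^2}^2\big).
\]
Under $\bar F$, the field $N\cW$ is a sum of independent centered terms, each of $L^2$-norm at most $Ar$. If $\sqrt{C_2}\,\lambda Ar\le\frac14$, Lemma \ref{lem:hilbert} bounds the right side by $3$. Then \eqref{eq:DV} yields
\begin{equation}\label{eq:good}
\E_F\Big[\1_\cG\sum_{i\in S}g(z_i)\Big]\le\frac{H+2}\lambda .
\end{equation}

We next show that $\cG^c$ is negligible under $F$. Let $n_r$ be the largest number of points $x_j$ in a closed disc of radius $r$. Then
\[
\|\cW\|_\infty\le\frac A{2\pi}\Big(\frac{n_r}N+Cr^2\Big).
\]
Put $\theta=\kappa/A$ and $k=\lceil\theta N\rceil$. For small $r$ we have $\cG^c\subset\{n_r\ge k\}$. On the latter event, some $k$ points lie within distance $2r$ of the one among them with the smallest index. Since $G_\Lambda\le1/4\pi$, a union bound and \eqref{eq:apriori} give
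\[
F(\cG^c)\le C_1^N2^Nr^{2(k-1)}\le r^{-2}(2C_1r^{2\theta})^N\le r^{-2}e^{-N},
\]
provided $r$ is small enough. We fix $r=r(A,\eps)$ satisfying all these conditions.

Everywhere $|\cW|\le A/\pi$, so $|g|\le Cw$. By \eqref{eq:crude} and the Cauchy--Schwarz inequality,
\[
\E_F\Big[\1_{\cG^c}\sum_{i\in S}|g(z_i)|\Big]\le CNr^{-1}e^{-N/2}\le C .
\]
Combining this with \eqref{eq:decouple}, \eqref{eq:ibp} and \eqref{eq:good}, we obtain
\begin{equation}\label{eq:near}
-\E_FU(\phi^{\rm n})\le\frac12I+\frac\eps2H+C .
\end{equation}

\smallskip
\emph{Step 3: The far field.}
Constants may now depend on $r$, but not on $\eta$. Consider the sets of pairs
\[
\mathcal D_1=\{\xi=\xi',\ |y-y'|\le\eta\},\qquad \mathcal D_2=\{|y-y'|\ge1/\eta\},\qquad \mathcal D_3=(\mathcal D_1\cup \mathcal D_2)^c .
\]
Note that $(\pi\otimes\pi)(\mathcal D_3)=\Theta_\eta(1)$. Define
\[
\phi^0(z,z')=-\frac12\1_{\mathcal D_1}\,\xi'K_r(x-x')\cdot\Big(x-\frac{y+y'}2\Big).
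\]
The set $\mathcal D_1$ is symmetric and $K_r$ is odd. Hence, by \eqref{eq:kernel},
\[
\phi^0(z,z')+\phi^0(z',z)=-\frac12\1_{\mathcal D_1}\,\xi\,K_r(x-x')\cdot(x-x')=0 .
\]
Thus $\phi^0_{ij}=-\phi^0_{ji}$. Setting $\psi=\phi^{\rm f}-\phi^0$, we conclude that
\begin{equation}\label{eq:cancel}
U(\phi^{\rm f})=U(\psi).
\end{equation}

Both $|\phi^{\rm f}|$ and $|\psi|$ are at most $C_3w(z)^{1/2}$. Put $\Phi=2\eps^{-1}C_3w^{1/2}$. Since $\Phi$ grows linearly in $|x-y|$, \eqref{eq:gauss} gives $P(e^{18\Phi})\le B$ for some $B=B(A,\eps)$. Lemma \ref{lem:quad} applies to $-\gamma\phi^{\rm f}$ for a small $\gamma=\gamma(A,\eps)>0$. So in all cases,
\begin{equation}\label{eq:farbad}
-\E_FU(\phi^{\rm f})\le C(H+2).
\end{equation}

Now suppose that $\Theta_\eta(1)\le\eta$, with $A\sqrt\eta<1$. We show that $\psi$ is small in $L^2(P\otimes P)$. All moments of $w$ are bounded conditionally on the marks, so $\mathcal D_3$ contributes at most $C\eta$ to $\|\psi\|^2_{L^2}$. On $\mathcal D_2$,
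\[
|K_r(x-x')|\le\frac C{1+|x-x'|}\le C\,\frac{(1+|x-y|)(1+|x'-y'|)}{1+|y-y'|}\le C\eta\,w(z)^{1/2}w(z')^{1/2},
\]
so $\mathcal D_2$ contributes at most $C\eta^2$. On $\mathcal D_1$,
\[
\psi=\xi'K_r(x-x')\cdot\Big(\beta(z)+\frac{x-y}2+\frac{y-y'}4\Big),
\]
so $\mathcal D_1$ contributes at most $C\pi(J)+C\eta^2$.

By Markov's inequality, outside a set of $y$ of $\pi$-measure at most $\sqrt\eta$, we have
\[
|\omega_0|\{y':\eta<|y-y'|<1/\eta\}\le A\,\pi\{(\xi',y'):\eta<|y-y'|<1/\eta\}\le A\sqrt\eta .
\]
For these $y$, Lemma \ref{lem:oseen} applies with $\zeta=A\sqrt\eta\ge\eta$. For the other $y$, Lemma \ref{lem:log} gives $J(y)\le C$. Altogether,
\[
\|\psi\|_{L^2(P\otimes P)}^2\le C\big(\varrho(A\sqrt\eta)+\sqrt\eta\big).
\]
Fix $\eta=\eta(A,\eps)$ so small that the right side is at most $(\eps\sigma(B)/2)^2$. Lemma \ref{lem:quad}, applied to $-2\psi/\eps$, and \eqref{eq:cancel} give
\begin{equation}\label{eq:fargood}
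-\E_FU(\phi^{\rm f})\le\frac\eps2(H+2)\qquad\text{if }\Theta_\eta(1)\le\eta .
\end{equation}
The proposition follows from \eqref{eq:split}, \eqref{eq:near}, \eqref{eq:farbad} and \eqref{eq:fargood}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eps=1/(4C_*)$, let $r,\eta$ be given by Proposition \ref{prop:key}, and set $\eta_0=\eta/2$.

\smallskip
\emph{Step 1: Counting the exceptional scales.}
Let $\mathcal B=\{s>0:\Theta_\eta(s)>\eta\}$. For each $d\ge0$, the set $\{s:\eta\sqrt s<d<\sqrt s/\eta\}$ has $\mathrm{d}s/s$-measure at most $4\log(1/\eta)$. By Fubini's theorem, the integral of the first term of \eqref{eq:Theta} against $\mathrm{d}s/s$ is at most $4\log(1/\eta)$. For $s\le\ell^2$, the second term is at most $\eta/2$ by \eqref{eq:ell}. Markov's inequality now gives
\begin{equation}\label{eq:count}
L(t):=\int_0^t\1_{\mathcal B}(s)\frac{\mathrm{d}s}s\le\frac8\eta\log\frac1\eta+\log\Big(1+\frac t{\ell^2}\Big).
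\end{equation}

\smallskip
\emph{Step 2: Gronwall's inequality.}
Fix $t>0$, $t_0\in(0,t/2)$ and $\delta\le r\sqrt{t_0}/N$. By Proposition \ref{prop:vortex}, $F_s^\delta$ is admissible at time $s$ for every $s>t_0$. Put $h(s)=H(F_s^\delta|\bar F_s^N)$. Lemma \ref{lem:evol}, Proposition \ref{prop:key} and \eqref{eq:lsiN} give, for almost every $s>t_0$,
\[
sh'(s)\le-\frac s2I(F^\delta_s|\bar F^N_s)+(\eps+C\1_{\mathcal B}(s))h(s)+C\le(-\eps+C\1_{\mathcal B}(s))h(s)+C .
\]
This is \eqref{eq:scheme}. By \eqref{eq:crude}, $h(2t_0)\le CN$. Therefore
\[
H(F_t^\delta|\bar F_t^N)\le e^{CL(t)}\Big(CN\Big(\frac{2t_0}t\Big)^{\eps}+\frac C\eps\Big).
\]

\smallskip
\emph{Step 3: Removing the regularization.}
As $\delta\to0$, $F_t^\delta$ converges weakly to $F_t^N$. Relative entropy is lower semicontinuous, so the last bound holds for $H(F_t^N|\bar F_t^N)$. This quantity does not depend on $t_0$. Letting $t_0\to0$ with $N$ fixed, we get $H(F_t^N|\bar F_t^N)\le Ce^{CL(t)}$. Together with \eqref{eq:count}, this proves \eqref{eq:main}.
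\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:measure} and \ref{cor:det}]
In Corollary \ref{cor:measure}, the law $\pi$ does not depend on $N$, and $\xi$ is a function of $y$. Hence \eqref{eq:ell} holds with some $\ell>0$ independent of $N$. If $\omega_0$ has one sign, and also in Corollary \ref{cor:det}, $\xi$ is constant and $\ell=\infty$ is allowed.

Let $\Psi$ be a measurable map from $E$ to a separable Hilbert space, with $\|\Psi\|\le M$. Apply Lemma \ref{lem:hilbert} under $\bar F^N_t$ to $Z_j=(\Psi(z_j)-P_{j,t}(\Psi))/(8M)$. By \eqref{eq:DV},
\[
\E_{F_t^N}\Big\|\frac1N\sum_j\big(\Psi(z_j)-P_{j,t}(\Psi)\big)\Big\|^2\le\frac{64M^2}N\big(H(F_t^N|\bar F_t^N)+2\big).
\]
The choices $\Psi=\xi\varphi(x)$ and $\Psi=\xi\delta_x\in H^{-s}$ give the bounds on $\omega_t^N-\omega_t$.

For i.i.d.\ marks, $F_t^N$ is symmetric by uniqueness in law. Thus $H(F_t^{N,k}|P_{1,t}^{\otimes k})\le\frac kNH(F_t^N|\bar F_t^N)$, and Pinsker's inequality gives the total variation bound. For deterministic marks, \eqref{eq:main} is the entropy bound of Corollary \ref{cor:det}.
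\end{proof}

\begin{remark}\label{rem:sharp}
Let $\omega_0=A\delta_0$. Then $\sum_ib_i^\delta\cdot x_i=0$, so the regularized system started at the origin has law $G_t^{\otimes N}$. By Appendix \ref{app}, the same is true of \eqref{eq:vortex}. In this case $\E|\langle\varphi,\omega_t^N-\omega_t\rangle|^2=A^2\operatorname{Var}_{G_t}(\varphi)/N$, so the rate $N^{-1/2}$ is optimal.
\end{remark}

\section{Estimates for the fundamental solution}\label{sec:fund}

By scaling and translation, it suffices to prove the three lemmas for $t=1$ and $y=0$. We write $p_s=p_s^0$.

\begin{proof}[Proof of Lemma \ref{lem:log}]
We work on the time interval $[\frac14,1]$, where $u$, $p$ and their space derivatives are bounded by constants depending only on $A$. Let $\mathsf L=\partial_s+u\cdot\nabla-\Delta$ and $q=p+\delta$ with $\delta\in(0,1)$, so that $\mathsf Lq=0$. Choose $M=M(A)$ with $l:=\log(M/q)\ge2$. Put
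\[
a=\frac{|\nabla q|^2}q,\qquad b=\frac{|\nabla^2q|^2}q .
\]
All these functions are bounded, so the maximum principle applies on $\R^2$.

For a smooth vector-valued function $v$, one has $\mathsf L(|v|^2/q)=2v\cdot \mathsf Lv/q-2q|\nabla(v/q)|^2$. By \eqref{eq:ubound}, $|\mathsf L\nabla q|\le C|\nabla q|$ and $|\mathsf L\nabla^2q|\le C(|\nabla q|+|\nabla^2q|)$. It follows that
\[
\mathsf La\le Ca,\qquad \mathsf La\le Ca-b+\frac{2a^2}q,\qquad \mathsf Lb\le C(a+b).
\]
A direct computation gives $\mathsf L(ql)=a$ and $\mathsf L(ql^2)=2(l-1)a\ge la$.

For large $M_1$, the function $(s-\frac14)a-M_1ql$ is a subsolution and is negative at $s=\frac14$. Hence $a\le Cql$ on $[\frac12,1]$. On that interval we then have $\mathsf La\le-b+Cla$, and so
\[
\mathsf L\big((s-\tfrac12)b+M_2a-M_3ql^2\big)\le(C-M_2)b+(C+CM_2-M_3)la .
\]
Choose $M_2$ and then $M_3$ so large that the right side is nonpositive and the function in parentheses is nonpositive at $s=\frac12$. We obtain $b\le Cql^2$ at $s=1$.

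Letting $\delta\to0$ gives $|\nabla\log p_1|^2+|\nabla^2p_1|/p_1\le C\log(M/p_1)$. The lower bound in \eqref{eq:gauss} finishes the proof.
\end{proof}

For Lemma \ref{lem:lsi}, the usual gradient estimate is not enough, since the bound $\|\nabla u_s\|_\infty\le C/s$ is not integrable at $0$. We combine it with hyperboundedness, which we derive from a Harnack inequality as in \cite{Wan97}. We write $\Ent_p(g)=p(g\log g)-p(g)\log p(g)$.

\begin{proof}[Proof of Lemma \ref{lem:lsi}]
For $s\in(0,1)$, let $T_sg(x)=\int\Gamma(1,x';s,x)g(x')\dd x'$. Then $p_s(T_sg)=p_1(g)$. We will fix $\theta\in(0,\frac12]$ in Step 2.

\smallskip
\emph{Step 1: The interval $[\theta,1]$.}
Let $g$ be smooth, bounded with bounded derivatives, and bounded away from zero. Differentiating the stochastic flow and using \eqref{eq:ubound}, we get $|\nabla T_sg|\le s^{-C}T_s|\nabla g|$. The backward equation and the Cauchy--Schwarz inequality then give
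\begin{equation}\label{eq:late}
\Ent_{p_1}(g)-\Ent_{p_\theta}(T_\theta g)=\int_\theta^1p_s\Big(\frac{|\nabla T_sg|^2}{T_sg}\Big)\mathrm{d}s\le\theta^{-C}p_1\Big(\frac{|\nabla g|^2}g\Big).
\end{equation}

\smallskip
\emph{Step 2: Hyperboundedness.}
Let $\bar X$ be the diffusion with drift $u$ started from $x$ at time $\theta$. The process $Z_s=\bar X_s+\frac{1-s}{1-\theta}(x'-x)$ starts from $x'$ and ends at $\bar X_1$. Its drift is $u_s(Z_s)+v_s$, where $|v_s|\le\bar v_s:=2\|u_s\|_\infty+2|x-x'|$. Girsanov's theorem and the Cauchy--Schwarz inequality give, for every bounded $g$,
\[
(T_\theta g(x))^2\le\exp\Big(\frac12\int_\theta^1\bar v_s^2\dd s\Big)T_\theta(g^2)(x')\le\theta^{-C}e^{4|x-x'|^2}\,T_\theta(g^2)(x').
\]
Divide by $e^{4|x-x'|^2}$ and integrate against $p_\theta(x')\dd x'$. By \eqref{eq:gauss},
\[
(T_\theta g(x))^2\le C\theta^{-C}e^{8|x|^2}p_1(g^2).
\]
Fix $\theta=\theta(A)$ so small that $p_\theta(e^{16|x|^2})\le C$. Then $T_\theta$ maps $L^2(p_1)$ to $L^4(p_\theta)$, with norm at most some $M=M(A)\geq 1$.

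\smallskip
\emph{Step 3: A defective inequality.}
The operator $T_\theta$ is also a contraction from $L^1(p_1)$ to $L^1(p_\theta)$. By the Riesz--Thorin theorem, for $\tau\in[0,1]$,
\[
\|T_\theta g\|_{L^{1/(1-3\tau/4)}(p_\theta)}\le M^\tau\|g\|_{L^{1/(1-\tau/2)}(p_1)} .
\]
Take $g$ as in Step 1 with $p_1(g)=1$. Equality holds at $\tau=0$, and differentiating there gives
\[
\tfrac34\Ent_{p_\theta}(T_\theta g)\le\tfrac12\Ent_{p_1}(g)+\log M .
\]
Inserting this in \eqref{eq:late}, we find $\frac13\Ent_{p_1}(g)\le Cp_1(|\nabla g|^2/g)+C$. By homogeneity and approximation,
\begin{equation}\label{eq:defective}
\Ent_{p_1}(h^2)\le Cp_1(|\nabla h|^2)+Cp_1(h^2),\qquad h\in H^1(p_1).
\end{equation}

\smallskip
\emph{Step 4: Removing the defect.}
By \eqref{eq:DV}, \eqref{eq:gauss} and \eqref{eq:defective},
\[
p_1(|x|^2h^2)\le Cp_1(|\nabla h|^2)+Cp_1(h^2).
\]
Suppose that $h$ has zero Lebesgue mean on the disc $\{|x|\le R\}$. On that disc $p_1$ is bounded above and below, so the Poincar\'e inequality of the disc gives
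\[
p_1(h^2)\le C_Rp_1(|\nabla h|^2)+CR^{-2}\big(p_1(|\nabla h|^2)+p_1(h^2)\big).
\]
Taking $R=R(A)$ large, we obtain $\operatorname{Var}_{p_1}(h)\le Cp_1(|\nabla h|^2)$ for all $h\in H^1(p_1)$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL14} states that
\[
\Ent_{p_1}(h^2)\le\Ent_{p_1}\big((h-p_1(h))^2\big)+2\operatorname{Var}_{p_1}(h).
\]
With \eqref{eq:defective}, this yields $\Ent_{p_1}(h^2)\le Cp_1(|\nabla h|^2)$. It remains to take $h=\sqrt{q/p_1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:oseen}]
Let $\varrho(\zeta)$ be the supremum of $J(0)$ over all data with $|\omega_0|(\R^2)\le A$ that satisfy the hypothesis at $y=0$. It is finite by Lemma \ref{lem:log}. Take $\zeta_n\to0$ and corresponding data $\omega_0^n$. We must show that $J^n(0)\to0$ along a subsequence.

\smallskip
\emph{Step 1: The limit flow is an Oseen vortex.}
We may assume that $\omega_0^n\{|y|\le\zeta_n\}\to\alpha$. Then $\omega^n_0\to\alpha\delta_0$ against compactly supported test functions. By the derivative bounds and the equations, we may also assume that $\omega^n\to\omega$ and $p^n\to p$, together with all space derivatives, locally uniformly in $(0,\infty)\times\R^2$.

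For $|x|\le R/2$, the region $\{|x'|>R\}$ contributes at most $CA/R$ to $K*\omega^n_t(x)$. Hence $u^n\to u=K*\omega$ locally uniformly. Thus $\omega$ is a classical solution of \eqref{eq:ns}, bounded away from $t=0$ in time, and in particular a mild solution.

By \eqref{eq:gauss} and the hypothesis on $\omega_0^n$, we have $|\omega_t|\le CG_{Ct}$. So $\omega$ is bounded in $L^1$ and belongs to $C((0,\infty);L^1\cap L^\infty)$. For $\varphi\in C_c^\infty$, \eqref{eq:gauss} also gives
\[
|\langle\varphi,\omega_t^n-\omega_0^n\rangle|\le C\sqrt t\,\|\nabla\varphi\|_\infty .
\]
Therefore $\omega$ has datum $\alpha\delta_0$. By Proposition \ref{prop:known}(i), $\omega_t=\alpha G_t$.

\smallskip
\emph{Step 2: The limit density is Gaussian.}
The limit $p_t$ is a probability density. It solves $\partial_tp+u\cdot\nabla p=\Delta p$, and it inherits the bounds of \eqref{eq:gauss} and Lemma \ref{lem:log}. Since $u_t(x)\cdot x=0$, the heat kernel solves the same equation. The Gaussian logarithmic Sobolev inequality gives
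\[
\frac{\mathrm{d}}{\mathrm{d}t}H(p_t|G_t)=-I(p_t|G_t)\le-\frac1tH(p_t|G_t).
\]
So $tH(p_t|G_t)$ is nonincreasing. It tends to $0$ as $t\to0$, because $H(p_t|G_t)\le C$ by \eqref{eq:gauss}. Hence $p_t=G_t$.

It follows that $\nabla\log p_1^n(x)\to-x/2$ pointwise. The integrand of $J^n(0)$ is at most $C(1+|x|^2)e^{-|x|^2/C}$, and dominated convergence concludes the proof.
\end{proof}

\appendix
\section{Well-posedness of the particle system}\label{app}

We need Osada's Gaussian upper bound \cite{Osa87} with explicit dependence on the dimension. We obtain it by the method of Davies \cite{Dav87} and Carlen and Loss \cite{CL95}.

\begin{lemma}\label{lem:davies}
Let $b$ be a smooth divergence-free field on $\R^n$, bounded together with its derivatives. Suppose that $b=\Div V$, where $V$ has operator norm at most $a$ everywhere. Put $\Lambda=4(1+a^2)$. Then the transition density of $\mathrm{d}X=b(X)\dd t+\sqrt2\dd B$ satisfies
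\[
q_t(y,x)\le(\pi t)^{-n/2}e^{-|x-y|^2/(4\Lambda t)} .
\]
\end{lemma}

\begin{proof}
Let $f\ge0$ solve $\partial_sf+b\cdot\nabla f=\Delta f$ with a nonzero datum in $C_c^\infty$. For $h\in\R^n$, the function $g=e^{h\cdot x}f$ solves
\[
\partial_sg=\Delta g-(2h+b)\cdot\nabla g+(|h|^2+b\cdot h)g .
\]
For $s\in[0,t)$, let $k(s)=2(t/(t-s))^{1/2}$ and $v=g^{k/2}/\|g^{k/2}\|_2$. Then
\[
\frac{\mathrm{d}}{\mathrm{d}s}\log\|g\|_{k}=\frac{k'}{k^2}\int v^2\log v^2-\frac{4(k-1)}{k^2}\|\nabla v\|_2^2+|h|^2+\int(b\cdot h)v^2 .
\]
Integration by parts gives $\int(b\cdot h)v^2\le2a|h|\|\nabla v\|_2\le k^{-1}\|\nabla v\|_2^2+ka^2|h|^2$. Also $4(k-1)/k^2\ge2/k$.

The Euclidean logarithmic Sobolev inequality reads $\int v^2\log v^2\le\kappa\|\nabla v\|_2^2-\frac n2\log(\pi e^2\kappa)$ for all $\kappa>0$. With $\kappa=k/k'=2(t-s)$, we obtain
\[
\frac{\mathrm{d}}{\mathrm{d}s}\log\|g\|_k\le-\frac n2\,\frac{k'}{k^2}\log\big(2\pi e^2(t-s)\big)+k(1+a^2)|h|^2 .
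\]
Integrating over $[0,t)$ gives $\|g_t\|_\infty\le(2\pi t)^{-n/4}e^{\Lambda|h|^2t}\|g_0\|_2$.

The adjoint evolution has the same form, with $(-b,-h)$ in place of $(b,h)$. So the same bound holds from $L^1$ to $L^2$. Composing the two bounds, each over a time $t/2$, we get
\[
e^{h\cdot(x-y)}q_t(y,x)\le(\pi t)^{-n/2}e^{\Lambda|h|^2t}.
\]
Finally, take $h=(x-y)/(2\Lambda t)$.
\end{proof}

We also use two theorems of Osada.
\begin{enumerate}
\item[(O1)] For any real circulations and distinct starting points, \eqref{eq:vortex} has a unique global strong solution, and almost surely no collision occurs (\cite{Osa85}; see also \cite{FHM14}).
\item[(O2)] In the setting of Lemma \ref{lem:davies}, $q_t(y,x)$ is H\"older continuous in $(t,y,x)$ on $\{t\ge\tau\}$ for each $\tau>0$. The exponent and the constant depend only on $n$, $a$ and $\tau$ (\cite{Osa87}; see also \cite[Section 3]{GMO88}).
\end{enumerate}

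\begin{proof}[Proof of Proposition \ref{prop:vortex}]
We condition on the marks and treat them as deterministic. Let $\mathcal O\subset\R^{2N}$ be the set of configurations of distinct points.

\smallskip
\emph{Step 1: The transition kernel.}
The field $b^\delta$ is the divergence of the block-diagonal matrix with blocks $\frac1N\sum_{j\ne i}\xi_jV_\delta(x_i-x_j)$. This matrix has operator norm at most $a=A/2\pi$, whatever $N$ and $\delta$ are. By Lemma \ref{lem:davies}, the transition kernel of the regularized system satisfies
\begin{equation}\label{eq:Q}
Q_t^\delta(y,\mathrm{d}x)\le(4\Lambda)^N\prod_{i=1}^NG_{\Lambda t}(x_i-y_i)\dd x .
\end{equation}
Let $y\in\mathcal O$. By (O1), the regularized and singular solutions started from $y$ almost surely coincide on any given bounded time interval once $\delta$ is small. Hence $Q^\delta_t(y,\cdot)$ converges to the law of the singular solution.

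By (O2), for $\varphi\in C_c(\R^{2N})$, the functions $(t,y)\mapsto Q_t^\delta\varphi(y)$ are equicontinuous on $(0,\infty)\times\R^{2N}$. Since $\mathcal O$ is dense, they converge everywhere to a continuous limit $Q_t\varphi(y)$. By \eqref{eq:Q}, $Q_t$ is a probability kernel that satisfies the same bound.

\smallskip
\emph{Step 2: Existence and uniqueness.}
Given $y\in\R^{2N}$, take $y^n\in\mathcal O$ with $y^n\to y$, and let $X^n$ be the corresponding solutions. By \eqref{eq:Q}, $\E|X^n(t)-X^n(s)|^4\le C_N|t-s|^2$. Thus $(X^n,B)$ converges in law along a subsequence to a pair $(X,B)$, and $B$ is a Brownian motion in the joint filtration.

For each $s>0$, $X(s)$ has a density by \eqref{eq:Q}, so $X(s)\in\mathcal O$ almost surely. The drift is continuous on $\mathcal O$. Hence $X$ solves the equation from time $s$ until its next collision, and by (O1) there is none. Letting $s\to0$ along a sequence, we see that $X$ is a solution in the sense of Definition \ref{def:vortex}.

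For any solution, (O1) gives $\E[\varphi(X(t))|\mathcal F_s]=Q_{t-s}\varphi(X(s))$ for $0<s<t$. By continuity, this extends to $s=0$. So $X$ is a Markov process with kernel $Q$, and its law is determined.

\smallskip
\emph{Step 3: The process $X^\delta$.}
The path $X$ stays in a compact subset of $\mathcal O$ on $[t_0,t]$, so $X^\delta(t)=X(t)$ for small $\delta$. The law of $X^\delta(t)$ is $(Q_{t_0}Q^\delta_{t-t_0})(y,\cdot)$. It has a smooth positive density, since $b^\delta$ is smooth and bounded with all its derivatives. Applying \eqref{eq:Q} to both kernels gives \eqref{eq:apriori} with $C_1=(4\Lambda)^2$.
\end{proof}

\end{document}
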